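\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb,mathrsfs,mathtools,bm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
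\title[Poisson toric degenerations of Schubert varieties]{Classification of Poisson toric degenerations of Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each seed of the cluster structure on a unipotent cell gives a toric degeneration of the corresponding Schubert variety. We prove a converse. The toric degenerations of a Schubert variety which respect the standard Poisson structure and the torus action are classified by the torus charts of its mirror, and their special fibers are automatically normal. In simply-laced type, we show that every open algebraic torus in the unipotent cell belongs to a seed of a cluster structure, and that these seeds account for all such degenerations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A valuation of full rank on a polarized variety determines a graded semigroup and a Newton--Okounkov body. When the semigroup is finitely generated, the variety degenerates to a toric variety \cite{And}. For Schubert varieties, this is known to happen for the valuations which produce
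\begin{enumerate}
\item[(i)] string polytopes \cite{Cal,Kav},
\item[(ii)] Nakashima--Zelevinsky polytopes \cite{FN},
\item[(iii)] the polytopes of extended $g$-vectors attached to cluster seeds \cite{FO}.
\end{enumerate}
Fujita--Oya \cite{FO} showed that (iii) contains (i) and (ii). It is then natural to ask what lies outside (iii). Mirror symmetry suggests an answer: toric degenerations of a variety should correspond to open algebraic tori in its mirror (see \cite{CCGGK,Cor}). The constructions of Gross--Hacking--Keel--Kontsevich \cite{GHKK} and Rietsch--Williams \cite{RW} pass from a \emph{cluster} torus to a degeneration. In this paper, we prove the correspondence in both directions, for all torus charts and for all degenerations compatible with the standard Poisson structure.

To state the results, let $G$ be a simply-connected semisimple algebraic group over $\C$, and $H\subset B$ a maximal torus and a Borel subgroup. Let $X(w)\subset G/B$ be a Schubert variety of dimension $m$, $\mathcal L_\lambda$ the line bundle associated with a dominant weight $\lambda$, and $U_w^-\subset X(w)$ the unipotent cell. We call a valuation $v$ on $\C(X(w))$ \emph{Poisson} if
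\[
v(\{f,f'\})\ge v(f)+v(f')\quad\text{and}\quad v(\xi f)\ge v(f)
\]
for all $f,f'$ and all $\xi\in\operatorname{Lie}(H)$, where the bracket is the standard one. This condition does not mention cluster algebras, and the valuations in (iii) satisfy it.

The ring $\C[U_w^-]$ is an upper cluster algebra with a basis of theta functions. Let $U_w^\vee$ be the spectrum of its mirror algebra (see Section \ref{ss:data}). By a \emph{torus chart} we mean a principal open subset isomorphic to $(\C^\times)^m$.

\begin{thmA}[{see Theorems \ref{t:charts} and \ref{t:main}}]
Let $v$ be a Poisson valuation on $\C(X(w))$ with $1$-dimensional leaves and value group $\Z^m$. The following are equivalent.
\begin{enumerate}
\item[{\rm(1)}] The semigroup of $(X(w),\mathcal L_\lambda,v)$ is finitely generated for some regular dominant $\lambda$.
\item[{\rm(2)}] It is finitely generated and saturated for every dominant $\lambda$.
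\item[{\rm(3)}] Every element of $\Z^m$ is the value of a regular function on $U_w^-$.
\end{enumerate}
If we identify two such valuations when they agree on the theta basis, then they are in bijection with the torus charts of $U_w^\vee$. The Newton--Okounkov bodies of $v$ are obtained by tropicalizing the superpotential in the corresponding chart.
\end{thmA}

The classification extends to families which are not assumed to come from a valuation (see Definition \ref{d:degeneration}).

\begin{thmB}[{Theorem \ref{t:families}}]
Let $\lambda$ be regular dominant. The special fibers of the Poisson toric degenerations of $(X(w),\mathcal L_\lambda)$ are precisely the normal toric varieties associated with the polytopes in Theorem A.
\end{thmB}

In simply-laced type, the mirror can be eliminated from the statement. For a seed $\mathbf s$, let $\mathscr U(\mathbf s)$ be its upper cluster algebra, and $v_{\mathbf s}$ any of the extended $g$-vector valuations of \cite[Definition 3.8]{FO}.

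\begin{thmC}[{Theorem \ref{t:seed}}]
Let $G$ be simply-laced. Every open algebraic torus in $U_w^-$ is the torus of a seed $\mathbf s$ with $\mathscr U(\mathbf s)=\C[U_w^-]$. These seeds can be chosen so that $\mathbf s\mapsto v_{\mathbf s}$ is a bijection from the open tori to the classes of valuations in Theorem A.
\end{thmC}

Thus, in simply-laced type, every Poisson toric degeneration arises from a cluster structure.

\begin{corD}[{Corollaries \ref{c:dense} and \ref{c:finite}}]
Let $G$ be simply-laced.
\begin{enumerate}
\item[{\rm(1)}] Suppose that $\C[U_w^-]$ is of finite, affine, or tubular cluster type. Then all open tori in $U_w^-$, and all Poisson toric degenerations of $X(w)$, come from the standard cluster structure. This applies to the full flag varieties of $SL_n$, $n\le6$, and of $Spin_8$.
\item[{\rm(2)}] Every Poisson valuation with $1$-dimensional leaves satisfies the conditions of Theorem A if and only if $\C[U_w^-]$ is of finite cluster type.
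\end{enumerate}
\end{corD}

We do not prove in general that the seeds in Theorem C form a single mutation class. This question is of the same nature as the reachability problem for maximal rigid modules over preprojective algebras (see \cite{GLS}). Outside Lie theory, charts not reachable by mutations do occur \cite{Zho}. We also make no claim about degenerations which are not Poisson.

Our main tools are the valuative independence and the reciprocity of theta functions, due to Cheung--Magee--Mandel--Muller \cite{CMMM}, who also used them to construct bases of spaces of sections. We show that finite generation forces all tropicalized theta functions to be linear on a common open cone. Reciprocity then makes the map sending a theta function to its lowest exponent continuous, and invariance of domain makes it surjective. Surjectivity in turn forces the mirror theta functions indexed by the cone to be the monomials of a torus chart.

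We close with some related work. For surfaces, toric degenerations were classified in Picard rank one by Hacking--Prokhorov \cite{HP}; see also \cite{Lut}. Liu--Xu--Zhuang \cite[Section 6]{LXZ} studied finite generation for the monomial valuations attached to a nodal cubic in $\mathbb P^2$. In higher dimensions, the polytopes coming from a given cluster structure are studied in \cite{BCMN,CKKP}, and are enumerated in small rank in \cite{CFHL,HKL}. Lemma \ref{l:chart} (3) is modeled on Qin's characterization of cluster monomials \cite{Qin}. The proof of Lemma \ref{l:same} is a commutative version of the computation of $\Lambda$-invariants by $g$-vectors in \cite{KasKim,Cao}. Theorem \ref{t:seed} is a converse to the description of cluster varieties by blow-ups in \cite{GHK}.

Section \ref{s:NO} describes the Poisson valuations. Section \ref{s:theta} recalls theta functions and gives the first properties of torus charts. Theorems A and B are proved in Sections \ref{s:mirror} and \ref{s:families}, and Theorem C and Corollary D in Section \ref{s:cluster}.

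\section{Newton--Okounkov bodies and Poisson valuations}\label{s:NO}

\subsection{Lowest term valuations}

Let $M$ be a lattice of rank $m$, $N$ its dual, and $a\cdot u$ the pairing. For a nonzero $f=\sum c_ax^a\in\C[M]$, let $\supp f$ be its set of exponents and $\Newt f$ its Newton polytope. Set
\[
\val_u(f)\coloneqq\min\{a\cdot u\mid a\in\supp f\}\qquad(u\in N_\R).
\]
This is a concave function of $u$. An \emph{order} on $M$ means a total order respecting the addition. The \emph{lowest term valuation} $v_<$ of an order $<$ sends $f$ to the smallest element of $\supp f$. Both $\val_u$ and $v_<$ extend to the fraction field. All valuations are trivial on $\C$ and take the value $\infty$ at $0$.

If $a_1,\dots,a_r>0$, then no nontrivial nonnegative integral combination of them vanishes. Hence
\begin{equation}\label{e:cone}
\{u\in N_\R\mid a_1\cdot u>0,\dots,a_r\cdot u>0\}
\end{equation}
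is a nonempty open convex cone.

\begin{defi}
An order is \emph{adjacent} to an open cone $\sigma\subset N_\R$ if $\sigma$ meets every cone \eqref{e:cone} formed from positive elements.
\end{defi}

An order is adjacent to each of its own cones \eqref{e:cone}. Every nonempty open cone has an adjacent order, given by a point with $\Q$-linearly independent coordinates. If $<$ is adjacent to $\sigma$, then $\val_u(f)=v_<(f)\cdot u$ on a nonempty open subset of $\sigma$. Therefore
\begin{equation}\label{e:adjacent}
\val_u(f)=a\cdot u\ \text{ for all }u\in\sigma\quad\Longrightarrow\quad v_<(f)=a.
\end{equation}

\subsection{Schubert varieties}

We follow \cite[Sections 2 and 5]{FO}. The variety $X(w)$ is normal, and $U_w^-$ is the intersection of the Schubert cell with the opposite big cell. Put $A\coloneqq\C[U_w^-]$. This ring is factorial \cite[Appendix B]{FO}.

Fix a reduced word $(i_1,\dots,i_m)$ for $w$. The unipotent minors
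\[
x_j\coloneqq D_{s_{i_1}\cdots s_{i_j}\varpi_{i_j},\varpi_{i_j}}\qquad(1\le j\le m)
\]
form the initial cluster of an upper cluster algebra structure on $A$, with invertible frozen variables \cite{BFZ}, \cite[Theorem 5.3]{FO}. We call it the \emph{standard} structure. Thus $A\subset\C[M]$ with $M=\Z^m$.

Let $\tau_\lambda$ be the lowest weight section of $\mathcal L_\lambda$, and $\mathscr D$ the set of prime divisors in $X(w)\setminus U_w^-$. By normality,
\begin{equation}\label{e:sections}
V_\lambda\coloneqq\tau_\lambda^{-1}H^0(X(w),\mathcal L_\lambda)=\{f\in A\mid\ord_D(f)+\ord_D(\tau_\lambda)\ge0\text{ for all }D\in\mathscr D\}.
\end{equation}
For $v=v_<$, define the semigroup
\[
S(\lambda,v)\coloneqq\{(k,v(f))\mid k\in\Z_{\ge0},\ f\in V_{k\lambda}\setminus\{0\}\}\subset\Z\times M.
\]
The Newton--Okounkov body $\Delta(\lambda,v)$ is the slice at $k=1$ of the closed cone generated by $S(\lambda,v)$. We call $S(\lambda,v)$ \emph{saturated} if it consists of all lattice points of this cone.

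The minor $D_{w\lambda,\lambda}\in V_\lambda$ is a monomial in the frozen variables. If $\lambda$ is regular, then $U_w^-$ is the nonvanishing locus of the section $D_{w\lambda,\lambda}\tau_\lambda^2$ of the ample bundle $\mathcal L_{2\lambda}$. Hence
\begin{equation}\label{e:exhaust}
A=\bigcup_{k>0}D_{w\lambda,\lambda}^{-k}V_{2k\lambda}.
\end{equation}

\subsection{Poisson valuations}

We use two facts about the standard Poisson structure on $G/B$. First, the $H$-orbits of symplectic leaves are the intersections of Schubert cells with opposite Schubert cells \cite{GY}. In particular, $U_w^-$ is one such orbit, and $X(w)$ and all $D\in\mathscr D$ are $H$-stable Poisson subvarieties. Second, $\{x_i,x_j\}\in\C x_ix_j$ for all $i,j$ \cite{KZ}.

Let $\Bbbk$ be $\C$ or $\C(t)$, and extend the bracket and the action of $\operatorname{Lie}(H)$ to $\Bbbk(x_1,\dots,x_m)$ by $\Bbbk$-linearity. Poisson valuations on this field, with values in any ordered abelian group, are defined as in the introduction.

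\begin{prop}\label{p:Poisson}
A valuation $\nu$ is Poisson if and only if
\begin{equation}\label{e:monomial}
\nu\Bigl(\sum_ac_ax^a\Bigr)=\min_a\nu(c_ax^a)\qquad(c_a\in\Bbbk).
\end{equation}
\end{prop}

\begin{proof}
Put $\partial_j\coloneqq x_j\,\partial/\partial x_j$. The derivations $x_i^{-1}\{x_i,\cdot\}$ and $\xi\in\operatorname{Lie}(H)$ are constant linear combinations of the $\partial_j$. They span the tangent spaces of $U_w^-$ where all $x_j\ne0$. Hence each $\partial_j$ is a constant linear combination of them.

If $\nu$ is Poisson, it follows that $\nu(\partial_jf)\ge\nu(f)$ for all $f$ and $j$. Each term of a Laurent polynomial $f$ has the form $P(\partial_1,\dots,\partial_m)f$ for a complex polynomial $P$, so its value is at least $\nu(f)$. This gives \eqref{e:monomial}.

Conversely, \eqref{e:monomial} gives $\nu(\partial_jf)\ge\nu(f)$ for Laurent polynomials, and then for their quotients. Since $\{f,f'\}$ is a constant linear combination of the products $\partial_if\,\partial_jf'$, the valuation is Poisson.
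\end{proof}

\begin{cor}\label{c:Poisson}
\begin{enumerate}
\item[{\rm(1)}] Up to isomorphism of value groups, the Poisson valuations on $\C(X(w))$ with $1$-dimensional leaves are the valuations $v_<$, where $<$ is an order on $M$.
\item[{\rm(2)}] For each $D\in\mathscr D$, there is $n_D\in N$ such that $\ord_D=\val_{n_D}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\nu$ be as in (1). If $a\ne0$ and $\nu(x^a)=0$, then $\nu(x^a-c)>0$ for some $c\in\C$, contrary to \eqref{e:monomial}. Hence $a\mapsto\nu(x^a)$ is injective and defines the required order. Conversely, $v_<$ satisfies \eqref{e:monomial}.

For (2), the maximal ideal of the local ring along $D$ is an $H$-stable Poisson ideal. Hence $\ord_D$ is Poisson.
\end{proof}

From now on, the value group of a valuation as in (1) is identified with $M$ in this way.

\section{Cluster algebras and theta functions}\label{s:theta}

\subsection{Seed data and mirrors}\label{ss:data}

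A \emph{seed datum} $(p,e)$ on $M$ consists of families $(p_k)_{k\in K}$ in $M$ and $(e_k)_{k\in K}$ in $N$, each of which extends to a basis, such that the matrix $\mathbf b=(p_j\cdot e_k)_{j,k\in K}$ is skew-symmetrizable. Extend $(e_k)$ to a basis of $N$. The monomials of the dual basis, together with the matrix whose rows are the $p_k$, form a seed $\mathbf s$ of full rank. The valuations $v_{\mathbf s}$ of \cite[Definition 3.8]{FO} are the $v_<$ such that $p_k>0$ for all $k$.

The Laurent polynomial rings of $\mathbf s$ and of its mutations are
\[
L\coloneqq\C[M],\qquad L_k\coloneqq\bigoplus_{a\in M}\C\,x^a(1+x^{p_k})^{-a\cdot e_k}.
\]
By \cite[Corollary 1.9]{BFZ}, the upper cluster algebra $\mathscr U(\mathbf s)$ equals
\[
A(p,e)\coloneqq L\cap\bigcap_{k\in K}L_k.
\]
Explicitly, $f\in L$ lies in $A(p,e)$ if and only if, for all $k\in K$ and $r>0$, its component of $e_k$-degree $-r$ is divisible by $(1+x^{p_k})^r$.

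The \emph{mirror} of $(p,e)$ is the seed datum $(e,p)$ on $N$, whose matrix is $\mathbf b^T$. We write $z^u$ for the monomials of $\C[N]$. There are surjections
\[
\theta\colon M\to\Z^K,\ \ a\mapsto(a\cdot e_k)_k,\qquad\theta\colon N\to\Z^K,\ \ u\mapsto(p_k\cdot u)_k.
\]
A datum is \emph{admissible} if $\mathbf b$ has a maximal green sequence. This property is preserved by $\mathbf b\mapsto-\mathbf b$ and by $\mathbf b\mapsto\mathbf b^T$.

For the initial seed of $U_w^-$, let $K$ be the set of unfrozen indices, $e_k$ the standard basis vectors, and $p_k$ the rows of the exchange matrix. The last nonzero entries of the $p_k$ are equal to $1$ and lie in distinct columns \cite[proof of Proposition 6.4]{FO}. Hence we obtain a seed datum with $A=A(p,e)$. It is admissible by \cite[Section 4]{SW}. We set
\[
A^\vee\coloneqq A(e,p)\subset\C[N],\qquad U_w^\vee\coloneqq\Spec A^\vee.
\]
Up to sign conventions, $A^\vee$ is the ring of regular functions on the Fock--Goncharov dual.

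\subsection{Theta functions}

\begin{thm}[{see \cite[Theorem 0.3, Section 7, Proposition 8.25, and Corollary 8.30]{GHKK}}]\label{t:GHKK}
For an admissible datum $(p,e)$, the theta functions $\vt_g$, $g\in M$, form a basis of $A(p,e)$ containing the cluster monomials. They have the form
\[
\vt_g=x^gF^{\mathbf b}_{\theta(g)}\bigl((x^{p_k})_{k\in K}\bigr),
\]
where $F^{\mathbf b}_\eta$ is a polynomial with constant term $1$ which depends only on $\mathbf b$ and $\eta\in\Z^K$.
\end{thm}

Denote by $\vt_u^\vee$, $u\in N$, the theta functions of the mirror datum.

\begin{thm}[{\cite{CMMM}}]\label{t:CMMM}
For an admissible datum and $u\in N$, the following hold.
\begin{enumerate}
\item[{\rm(1)}] {\rm(Valuative independence.)} For every finite sum,
$\val_u(\sum_gc_g\vt_g)=\min_{c_g\ne0}\val_u(\vt_g)$.
\item[{\rm(2)}] {\rm(Reciprocity.)} For every $g\in M$, we have $\val_u(\vt_g)=\val_g(\vt_u^\vee)$.
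\end{enumerate}
\end{thm}

Part (1) extends to $u\in N_\R$ by homogeneity and continuity. It implies that
\begin{equation}\label{e:Newton}
\Newt\vt_g\subset\Newt f\quad\text{whenever $\vt_g$ occurs in the expansion of $f$.}
\end{equation}

\begin{lem}\label{l:injective}
For every order, the map $g\mapsto v_<(\vt_g)$ is injective. Hence $v_<(f)$ is the smallest value of a theta function occurring in $f$.
\end{lem}

\begin{proof}
Suppose that $g\ne h$ and $v_<(\vt_g)=v_<(\vt_h)=a$. Choose $u\in N$ such that $a$ is the unique minimizer of $u$ on $\supp\vt_g\cup\supp\vt_h$. A nontrivial combination of $\vt_g$ and $\vt_h$ in which $x^a$ cancels contradicts Theorem \ref{t:CMMM} (1).
\end{proof}

\subsection{Torus charts}

Let $(p,e)$ be admissible. A \emph{torus chart} of $A(p,e)$ is a localization $T=A(p,e)[f^{-1}]$ which is a Laurent polynomial ring $\C[y_1^{\pm1},\dots,y_m^{\pm1}]$. Since $A$ is factorial, its torus charts are the coordinate rings of all open algebraic tori in $U_w^-$.

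We call a rational differential form \emph{logarithmic} on a Laurent polynomial ring if it is a constant linear combination of wedge products of the forms $\dlog y_j$, where the $y_j$ are the coordinates. For example, $\Omega\coloneqq\dlog x_1\wedge\dots\wedge\dlog x_m$ is logarithmic on $L$ and on all $L_k$.

By its definition, $A(p,e)$ is a Krull domain. Its local ring at a prime of height one is a local ring of $L$ or of some $L_k$. In particular, $\Omega$ has neither a zero nor a pole at such a prime.

\begin{lem}\label{l:chart}
Let $T$ be a torus chart.
\begin{enumerate}
\item[{\rm(1)}] A form which is logarithmic on $L$ and on all $L_k$ is logarithmic on $T$.
\item[{\rm(2)}] Up to isomorphism of value groups, the lowest term valuations in the coordinates $y$ are the same as those in the coordinates $x$.
\item[{\rm(3)}] Let $h\in A(p,e)$ be invertible in $T$. Every nonzero $h'\in A(p,e)$ with $\Newt h'\subset\Newt h$ is proportional to $h$. In particular, $h$ is proportional to a theta function.
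\end{enumerate}
\end{lem}

\begin{proof}
(1) The form is regular in codimension one on $\Spec T$. It is a combination of wedge products of logarithmic derivatives, so it has at most logarithmic poles at the generic points of the boundary of a smooth toric compactification. Hence it is a global section of the bundle of logarithmic forms. This bundle is trivial, and (1) follows.

(2) By (1), the determinant $\det(\partial\log x_j/\partial\log y_i)$ is a nonzero constant. Let $v'$ be a lowest term valuation in $y$, and put $a_j\coloneqq v'(x_j)\in\Z^m$. The $(i,j)$-entry of the matrix is the $i$-th coordinate of $a_j$ plus an element of positive value. Hence $\det(a_1,\dots,a_m)\ne0$. Distinct monomials in $x$ therefore have distinct values, and $v'$ is a lowest term valuation in $x$. The argument is symmetric in $x$ and $y$.

(3) We have $v_<(h')\ge v_<(h)$ for every order on $M$. By (2), the same holds for every lowest term valuation in $y$. Since $h$ is a scalar multiple of a monomial in $y$, no other monomial in $y$ can occur in $h'$. The last assertion follows from \eqref{e:Newton}.
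\end{proof}

For a torus chart $T=A(p,e)[f^{-1}]$, set
\[
\Gamma_T\coloneqq\{g\in M\mid\vt_g\text{ is invertible in }T\}.
\]
For $g,h\in\Gamma_T$, the product $\vt_g\vt_h$ is proportional to a theta function by Lemma \ref{l:chart} (3). Comparing lowest terms for an order with all $p_k>0$, we find
\begin{equation}\label{e:Gamma}
\vt_g\vt_h=\vt_{g+h}\qquad(g,h\in\Gamma_T).
\end{equation}
Every monomial of $T$ lies in $A(p,e)$ after multiplication by a power of $f$. Hence the monoid $\Gamma_T$ has rank $m$. Let $C_T\subset M_\R$ be the interior of the cone it generates.

\begin{defi}
A nonempty open convex cone $C\subset M_\R$ is \emph{multiplicative} if
\begin{enumerate}
\item[(i)] $\vt_g\vt_h=\vt_{g+h}$ for all $g,h\in C\cap M$;
\item[(ii)] for $g\in C\cap M$, $h\in M$, and $k\gg0$, all theta functions occurring in $\vt_h\vt_{kg}$ have index in $C$.
\end{enumerate}
\end{defi}

\begin{lem}\label{l:multiplicative}
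Let $C$ be multiplicative. The map $g\mapsto\vt_g$ on $C\cap M$ extends to a group homomorphism $g\mapsto y^g$ on $M$, and
\[
T(C)\coloneqq\bigoplus_{g\in M}\C y^g
\]
is a torus chart with $C\subset C_{T(C)}$. If $T$ is a torus chart with $C_T\subset C$, then $T=T(C)$ and $C_T=C$.
\end{lem}

\begin{proof}
The semigroup $C\cap M$ generates $M$, which gives the extension. Fix $g\in C\cap M$. Finitely many distinct $y^h$ become distinct theta functions after multiplication by $y^{kg}$ for $k\gg0$. Hence they are linearly independent and lie in $A(p,e)[\vt_g^{-1}]$. By (ii), they span this ring. Thus
\[
T(C)=A(p,e)[\vt_g^{-1}]\quad\text{for every }g\in C\cap M,
\]
and $C\subset C_{T(C)}$.

Now let $T=A(p,e)[f^{-1}]$ with $C_T\subset C$. The element $f$ is proportional to $\vt_{g_0}$ for some $g_0\in\Gamma_T$. Take $g_1\in\Gamma_T\cap C_T$. Then $g\coloneqq g_0+g_1$ lies in $C$, and $T=A(p,e)[\vt_g^{-1}]=T(C)$. Hence $C\subset C_T$ as well.
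\end{proof}

\section{Relation with torus charts of the mirror}\label{s:mirror}

From now on, $(p,e)$ is the initial datum of $U_w^-$.

\subsection{Chambers}

For $g\in M$ and $u\in N_\R$, write $[g,u]\coloneqq\val_u(\vt_g)$.

\begin{defi}
A \emph{chamber} is a maximal nonempty open convex cone $\sigma\subset N_\R$ on which all the functions $[g,\cdot\,]$, $g\in M$, are linear. We define $\ell_\sigma\colon M\to M$ by
\[
[g,u]=\ell_\sigma(g)\cdot u\qquad(u\in\sigma).
\]
\end{defi}

Suppose that all $[g,\cdot\,]$ are linear on a nonempty open set, with slopes $\ell(g)$. Each $\ell(g)$ is a vertex of $\Newt\vt_g$. The interior of the intersection of the normal cones at these vertices is the unique chamber containing that set. In particular, distinct chambers are disjoint, and $\ell_\sigma$ determines $\sigma$.

If $<$ is adjacent to $\sigma$, then \eqref{e:adjacent} gives
\begin{equation}\label{e:ell}
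v_<(\vt_g)=\ell_\sigma(g)\qquad(g\in M).
\end{equation}
Hence an order is adjacent to at most one chamber.

\begin{ex}
Let $G=SL_3$, and take the reduced word $(1,2,1)$. Then $K=\{1\}$ and $x^{p_1}=x_3/x_2$. With $[r]_+\coloneqq\max\{r,0\}$, we have
\[
\vt_g=x^g(1+x_3/x_2)^{[-g_1]_+},\qquad\vt_u^\vee=z^u(1+z_1)^{[u_2-u_3]_+}.
\]
Hence $[g,u]=g\cdot u-[-g_1]_+[u_2-u_3]_+$. The two chambers are $\{u_3>u_2\}$ and $\{u_3<u_2\}$, one for each seed.
\end{ex}

\begin{prop}\label{p:bijective}
For every chamber $\sigma$, the map $\ell_\sigma\colon M\to M$ is bijective.
\end{prop}

\begin{proof}
Choose an order adjacent to $\sigma$. By \eqref{e:ell} and Lemma \ref{l:injective}, the map $\ell_\sigma$ is injective, and its image is the monoid $v_<(A\setminus\{0\})$.

Take linearly independent $u_1,\dots,u_m\in\sigma\cap N$. By reciprocity,
\[
\ell_\sigma(g)\cdot u_i=\val_g(\vt^\vee_{u_i})\qquad(1\le i\le m).
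\]
These formulas extend $\ell_\sigma$ to a continuous map $M_\R\to M_\R$ which is rational linear on each cone of a finite complete rational fan. The set of pairs $(g,h)$ with $\ell_\sigma(g)=\ell_\sigma(h)$ is a finite union of rational polyhedral cones, and all its rational points lie on the diagonal. Hence the extension is injective.

By invariance of domain, its image is open. The image contains $0$ and is stable under positive dilations, so it is $M_\R$. Consequently, every $a\in M$ has a positive multiple in the monoid $\ell_\sigma(M)$. If $a$ and $-ka$ belong to this monoid, then so does $-a=(k-1)a-ka$. Thus $\ell_\sigma(M)$ is a group. It contains the basis $v_<(x_1),\dots,v_<(x_m)$, so it equals $M$.
\end{proof}

\begin{prop}\label{p:surjective}
An order is adjacent to a chamber if and only if $v_<(A\setminus\{0\})=M$.
\end{prop}

\begin{proof}
Necessity follows from Proposition \ref{p:bijective}. Conversely, take $f_1,\dots,f_r\in A$ whose values generate $M$ as a monoid. Let $\sigma$ be the set of $u$ such that $v_<(f_i)$ is the unique minimizer of $u$ on $\supp f_i$ for every $i$. This is a cone of the form \eqref{e:cone}.

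Given $g$, choose a product $f$ of the $f_i$ with $v_<(f)=v_<(\vt_g)\eqqcolon a$. By Lemma \ref{l:injective}, the function $\vt_g$ occurs in $f$. Hence $a\in\Newt\vt_g\subset\Newt f$. Since $\val_u(f)=a\cdot u$ for $u\in\sigma$, we obtain $[g,u]=a\cdot u$ there. Thus $\sigma$ lies in a chamber.
\end{proof}

\begin{thm}\label{t:charts}
Every chamber is multiplicative for the mirror datum. The map $\sigma\mapsto T(\sigma)$ is a bijection from the chambers to the torus charts of $A^\vee$, with inverse $T\mapsto C_T$.
\end{thm}

\begin{proof}
Let $\sigma$ be a chamber, $u\in\sigma\cap N$, and $n\in N$. Suppose that $\vt^\vee_{n'}$ occurs in $\vt^\vee_n\vt^\vee_u$. Valuative independence for the mirror, together with reciprocity, gives
\[
[g,n']\ge[g,n]+[g,u]\qquad(g\in M).
\]
Given $a\in M$, take $g=\ell_\sigma^{-1}(a)$, using Proposition \ref{p:bijective}. Since $a\in\supp\vt_g$, we have $a\cdot n'\ge[g,n']$. Therefore
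\begin{equation}\label{e:key}
a\cdot(n'-u)\ge[\ell_\sigma^{-1}(a),n]\qquad(a\in M).
\end{equation}

If $n\in\sigma$, the right-hand side is $a\cdot n$, so $n'=n+u$. The coefficient of $\vt^\vee_{n+u}$ is $1$ by Theorem \ref{t:GHKK}. This proves condition (i) of multiplicativity.

For arbitrary $n$, apply \eqref{e:key} to the elements of a basis of $M$ and to their negatives. We see that $n'-u$ lies in a finite set independent of $u$. After replacing $u$ by $ku$ with $k\gg0$, all the indices $n'$ thus lie in $\sigma$. This proves condition (ii).

Now let $T$ be a torus chart of $A^\vee$. By \eqref{e:Gamma}, the function $u\mapsto[g,u]=\val_g(\vt_u^\vee)$ is additive on $\Gamma_T$. Being continuous and homogeneous, it is linear on $C_T$. Hence $C_T$ lies in a chamber $\sigma$, and Lemma \ref{l:multiplicative} gives $C_T=\sigma$ and $T=T(\sigma)$.

Finally, for any chamber $\sigma$, the chamber $C_{T(\sigma)}$ contains $\sigma$ and so equals it.
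\end{proof}

\subsection{Finitely generated semigroups}

For $D\in\mathscr D$, set $W_D\coloneqq\vt^\vee_{n_D}$. The sum $\sum_DW_D$ is the \emph{superpotential} of $X(w)$. For a chamber $\sigma$, let $\supp_\sigma W_D\subset N$ be the set of exponents of $W_D$ in the chart $T(\sigma)=\bigoplus_{n\in N}\C y^n$.

\begin{thm}\label{t:main}
For an order on $M$ and $v=v_<$, the following are equivalent.
\begin{enumerate}
\item[{\rm(1)}] $S(\lambda,v)$ is finitely generated for some regular dominant $\lambda$.
\item[{\rm(2)}] $S(\lambda,v)$ is finitely generated and saturated for every dominant $\lambda$.
\item[{\rm(3)}] $v(A\setminus\{0\})=M$.
\item[{\rm(4)}] The order is adjacent to a chamber $\sigma$.
\end{enumerate}
In this case, $\Delta(\lambda,v)$ is the rational polytope
\[
\Delta_\sigma(\lambda)\coloneqq\{a\in M_\R\mid a\cdot n+\ord_D(\tau_\lambda)\ge0\text{ for all }D\in\mathscr D\text{ and }n\in\supp_\sigma W_D\}.
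\]
\end{thm}

\begin{proof}
Clearly (2) implies (1). Conditions (3) and (4) are equivalent by Proposition \ref{p:surjective}. For the remaining implications, note that every subspace of $A$ defined by lower bounds on the $\ord_D$ is spanned by theta functions. This follows from Corollary \ref{c:Poisson} (2) and valuative independence.

Assume (1), and choose $f_i\in V_{k_i\lambda}$, $1\le i\le r$, such that the $(k_i,v(f_i))$ generate $S(\lambda,v)$. Let $\sigma$ be the set of $u$ such that $v(f_i)$ is the unique minimizer of $u$ on $\supp f_i$ for every $i$. The order is adjacent to $\sigma$.

Fix $k>0$ and put $V\coloneqq D_{w\lambda,\lambda}^{-k}V_{2k\lambda}$. This space has a basis $b_1,\dots,b_d$ with distinct values, each of whose elements is $D_{w\lambda,\lambda}^{-k}$ times a product of the $f_i$. For $u\in\sigma$, the $u$-initial forms of the $b_j$ are scalar multiples of the distinct monomials $x^{v(b_j)}$. Hence this basis splits the filtration of $V$ by $\val_u$. So does the theta basis of $V$. The two bases therefore have the same values of $\val_u$, counted with multiplicity, and
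\[
\sum_{g\,:\,\vt_g\in V}[g,u]=\sum_{j=1}^dv(b_j)\cdot u\qquad(u\in\sigma).
\]
If a finite sum of concave homogeneous functions is linear, then each of them is linear. By \eqref{e:exhaust}, every theta function belongs to $V$ for some $k$. Hence $\sigma$ lies in a chamber, which proves (4).

Assume (4). For $g\in M$, reciprocity gives $\val_g(y^n)=\ell_\sigma(g)\cdot n$ for $n\in\sigma\cap N$, and hence for all $n\in N$. Multiplication by $y^{ku}$, with $u\in\sigma\cap N$ and $k\gg0$, turns the Laurent expansion of $W_D$ into an expansion in theta functions. By valuative independence, we conclude that
\[
\ord_D(\vt_g)=\val_g(W_D)=\min\{\ell_\sigma(g)\cdot n\mid n\in\supp_\sigma W_D\}.
\]
Now \eqref{e:sections}, \eqref{e:ell}, and Proposition \ref{p:bijective} show that
\[
S(\lambda,v)=\{(k,a)\in\Z_{\ge0}\times M\mid a\cdot n+k\ord_D(\tau_\lambda)\ge0\text{ for all }D\text{ and }n\in\supp_\sigma W_D\}.
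\]
This gives the formula for $\Delta(\lambda,v)$, and Gordan's lemma gives (2).
\end{proof}

By \eqref{e:ell}, two of these valuations agree on the theta basis if and only if they have the same chamber. Theorem A now follows from Corollary \ref{c:Poisson} (1) and Theorems \ref{t:charts} and \ref{t:main}.

\section{Relation with flat families}\label{s:families}

Let $\lambda$ be regular dominant, and put $R\coloneqq\bigoplus_{k\ge0}V_{k\lambda}\tau_\lambda^k$, so that $X(w)=\Proj R$.

\begin{defi}\label{d:degeneration}
A \emph{toric degeneration} of $(X(w),\mathcal L_\lambda)$ is a finitely generated graded $\C[t]$-subalgebra $\mathcal R\subset R[t^{\pm1}]$, with $\deg t=0$, such that
\begin{enumerate}
\item[(i)] $\mathcal R_0=\C[t]$ and $\mathcal R[t^{-1}]=R[t^{\pm1}]$;
\item[(ii)] $\mathcal R/t\mathcal R\simeq\C[S]$ as graded algebras, for a graded affine semigroup $S$.
\end{enumerate}
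It is \emph{Poisson} if the following conditions hold as well:
\begin{enumerate}
\item[(iii)] the bracket and the $H$-action on $X(w)\times\C^\times$ extend to $\Proj\mathcal R$;
\item[(iv)] on the special fiber $X_0=\Proj\C[S]$, the bracket is invariant under the dense torus, and $H$ acts through that torus.
\end{enumerate}
\end{defi}

The family $\Proj\mathcal R\to\Spec\C[t]$ is flat. We assume neither that it is $\C^\times$-equivariant nor that $S$ is saturated.

\begin{thm}\label{t:families}
Up to isomorphism, the semigroups of the Poisson toric degenerations of $(X(w),\mathcal L_\lambda)$ are precisely the semigroups of lattice points in the cones over the polytopes $\Delta_\sigma(\lambda)$.
\end{thm}

\begin{proof}
Let $\mathcal R$ be a Poisson toric degeneration. Since $t$ is prime in $\mathcal R$, the order of vanishing in $t$ is a valuation $\nu$ on the fraction field of $\mathcal R$, and
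\[
\mathcal R=\{s\in R[t^{\pm1}]\mid\nu(s)\ge0\}.
\]
By (iii), the restriction of $\nu$ to $\C(X(w))(t)$ is Poisson. Proposition \ref{p:Poisson} gives $u\in N$ such that
\begin{equation}\label{e:nu}
\nu\Bigl(\sum_it^if_i\Bigr)=\min_i\bigl(i+\val_u(f_i)\bigr)\qquad(f_i\in\C[M]).
\end{equation}
Hence $\C(X_0)$ is the rational function field in the residues $\bar x_j$ of the elements $t^{-u_j}x_j$. The bracket and the $H$-action are given by the same formulas in the $\bar x_j$ as in the $x_j$. Dividing by powers of $t^{-\nu(\tau_\lambda)}\tau_\lambda$, we identify $(\mathcal R/t\mathcal R)_k$ with the span $\operatorname{in}_u(V_{k\lambda})$ of the $u$-initial forms of elements of $V_{k\lambda}$, written in the $\bar x_j$.

Take a lowest term valuation $v_0$ on $\C(X_0)$ in the coordinates of the dense torus. Its semigroup on $\mathcal R/t\mathcal R$ is isomorphic to $S$. By (iv), it is Poisson. Hence, by Corollary \ref{c:Poisson} (1), it is the lowest term valuation in the $\bar x_j$ for an order $<_0$ on $M$.

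Let $<$ be the order which compares elements first by $u$ and then by $<_0$. Since $\operatorname{in}_u(V_{k\lambda})$ is graded by $u$, we have
\[
v_<(V_{k\lambda}\setminus\{0\})=v_0(\operatorname{in}_u(V_{k\lambda})\setminus\{0\}).
\]
Thus $S(\lambda,v_<)\simeq S$ is finitely generated, and Theorem \ref{t:main} gives the asserted form of $S$.

Conversely, let $\sigma$ be a chamber and $u\in\sigma\cap N$. Define $\nu$ by \eqref{e:nu}, and let $\mathcal R_k$ consist of the elements $f\tau_\lambda^k$ with $f\in V_{k\lambda}[t^{\pm1}]$ and $\nu(f)\ge0$. By valuative independence, $\mathcal R_k$ has the $\C[t]$-basis
\[
t^{-[g,u]}\vt_g\tau_\lambda^k\qquad(\vt_g\in V_{k\lambda}).
\]
The $u$-initial form of $\vt_g$ is a multiple of $x^{\ell_\sigma(g)}$, so $\mathcal R/t\mathcal R$ is the required semigroup algebra. Lifts of its generators from these bases generate $\mathcal R$, by Nakayama's lemma for the grading by powers of $t$.

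The ring of the affine open set defined by one of these generators is the intersection of its localization at $t$ with $\{\nu\ge0\}$. Both are stable under the bracket and under $H$, so (iii) holds. The formulas in the $\bar x_j$ give (iv).
\end{proof}

\section{Relation with cluster structures}\label{s:cluster}

In this section, $G$ is simply-laced, so $\mathbf b^T=-\mathbf b$.

\subsection{Torus charts of the unipotent cell}

We have $A=A(-p,e)$. Let $\vt_g^-$ be the theta functions of this datum. In this section, multiplicative cones in $M_\R$, and the cones $C_T$ of charts of $A$, refer to the basis $(\vt_g^-)$.

The data $(-p,e)$ and $(e,p)$ have the same matrix $-\mathbf b$. Hence $\vt_g^-$ and $\vt_u^\vee$ are given by the same polynomial $F^{-\mathbf b}_\eta$ whenever $\theta(g)=\theta(u)=\eta$. In either algebra, the expansion of a product of two theta functions amounts to the same identity
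\begin{equation}\label{e:transfer}
F^{-\mathbf b}_\eta(X)\,F^{-\mathbf b}_{\eta'}(X)=\sum_{c\in\Z^K}\alpha_cX^cF^{-\mathbf b}_{\eta+\eta'-c\mathbf b}(X)
\end{equation}
in independent variables $X=(X_k)_{k\in K}$.

If $\theta(u_0)=0$, then $[g,u+u_0]=[g,u]+g\cdot u_0$. Hence every chamber $\sigma$ is the full preimage of $\theta(\sigma)$. Set
\[
\sigma^-\coloneqq\{g\in M_\R\mid\theta(g)\in\theta(\sigma)\}.
\]

\begin{lem}\label{l:transfer}
The cone $\sigma^-$ is multiplicative. The map $\sigma\mapsto T(\sigma^-)$ is a bijection from the chambers to the torus charts of $A$, and $C_{T(\sigma^-)}=\sigma^-$.
\end{lem}

\begin{proof}
Multiplicativity follows from Theorem \ref{t:charts} and \eqref{e:transfer}. Let $T$ be a torus chart of $A$. By \eqref{e:Gamma} and \eqref{e:transfer}, we have $\vt_u^\vee\vt_{u'}^\vee=\vt_{u+u'}^\vee$ on the monoid
\[
\{u\in N\mid\theta(u)\in\theta(\Gamma_T)\},
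\]
which has rank $m$. By reciprocity, the interior of its cone lies in a chamber $\sigma$. Thus $C_T\subset\sigma^-$, and Lemma \ref{l:multiplicative} gives $T=T(\sigma^-)$ and $C_T=\sigma^-$.

The cones $\sigma^-$ are pairwise disjoint, and $\sigma^-\subset C_{T(\sigma^-)}$. Hence $C_{T(\sigma^-)}=\sigma^-$ for every $\sigma$, which also proves injectivity.
\end{proof}

Fix a chamber $\sigma$, and write $T\coloneqq T(\sigma^-)=\bigoplus_{g\in M}\C y^g$. For an order with all $p_k<0$, the lowest term of $y^g$ is $x^g$. We show that the same holds for the orders adjacent to $\sigma$.

\begin{lem}\label{l:same}
If $<$ is adjacent to $\sigma$, then $v_<(y^h)=h$ for all $h\in M$. Thus $v_<$ is also the lowest term valuation in $y$ for the same order.
\end{lem}

\begin{proof}
Choose a skew-symmetric form $\Lambda$ on $M_\Q$ such that $\Lambda(p_k,a)=a\cdot e_k$ for all $k$ and $a$. This is possible because the $p_k$ are independent and $\mathbf b$ is skew-symmetric. Define an auxiliary bracket by $\{x^a,x^b\}'\coloneqq\Lambda(a,b)x^{a+b}$. The elements $x^a(1+x^{p_k})^{-a\cdot e_k}$ satisfy the same relations, so this bracket preserves every $L_k$, and hence $A$ (cf.\ \cite{GSV}).

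For $g,h\in\sigma^-\cap M$, the support of $\{y^g,y^h\}'$ lies in $\Newt(y^{g+h})$. By Lemma \ref{l:chart} (3), this bracket is a scalar multiple of $y^{g+h}$. For any lowest term valuation $v$ in $x$, the scalar equals $\Lambda(v(y^g),v(y^h))$. Comparing with an order for which all $p_k<0$, and using bilinearity, we obtain
\begin{equation}\label{e:Lambda}
\Lambda(v(y^g),v(y^h))=\Lambda(g,h)\qquad\text{for all }g,h\in M\text{ and all }v.
\end{equation}

Let $g\in\sigma^-\cap M$, and let $a\in M$ satisfy $a\cdot e_k\ge0$ for all $k$, so that $x^a\in A$. We compute
\[
\mu\coloneqq\min_v\Lambda(v(x^a),v(y^g))
\]
in two ways.

First, $v(x^a)=a$, and $v(y^g)$ runs over the vertices of $\Newt(y^g)$. These include $g$ and lie in $g-\sum_k\Z_{\ge0}p_k$. Since $\Lambda(a,-p_k)=a\cdot e_k\ge0$, we have $\mu=\Lambda(a,g)$.

Second, by Lemma \ref{l:chart} (2), we have $v(x^a)=v(y^b)$, where $b$ runs over the vertices of the Newton polytope of $x^a$ in the coordinates $y$. By \eqref{e:Lambda}, we have $\mu=\min_b\Lambda(b,g)$.

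Put $u\coloneqq\Lambda(\cdot,g)\in N_\Q$, and let $\val_u^y$ be the valuation defined like $\val_u$ in the coordinates $y$. We have shown that $\val_u^y(x^a)=a\cdot u$ for the elements $a$ above, and these generate $M$. Refining $u$ to an order and applying Lemma \ref{l:chart} (2), we see that the value of $\val_u^y$ on a Laurent polynomial in $x$ is the minimum of its values on the terms. Hence $\val_u^y=\val_u$, and so
\begin{equation}\label{e:same}
\val_u(y^h)=h\cdot u\qquad(h\in\sigma^-\cap M).
\end{equation}

Here $\theta(u)=\theta(g)$ is an arbitrary lattice point of $\theta(\sigma)$. The equality \eqref{e:same} is preserved when $u$ is dilated or is translated by $\ker\theta$. By continuity, it holds for all $u\in\sigma$. Now \eqref{e:adjacent} gives $v_<(y^h)=h$ for $h\in\sigma^-\cap M$, and hence for all $h\in M$.
\end{proof}

\subsection{Seeds from torus charts}

Choose an integral skew-symmetric form $\omega$ on $N$ such that $\omega(e_k,u)=p_k\cdot u$ for all $k\in K$. We identify it with the $2$-form
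\[
\sum_{i<j}\omega(e_i,e_j)\dlog x_i\wedge\dlog x_j.
\]
This form is logarithmic on every cluster torus of the standard structure, and its unfrozen rows there form the exchange matrix of that seed \cite{GSV,FG}.

\begin{thm}\label{t:seed}
For every chamber $\sigma$, there is a seed $\mathbf s$ with skew-symmetric principal part such that
\begin{enumerate}
\item[{\rm(1)}] the Laurent polynomial ring of $\mathbf s$ is $T(\sigma^-)$, and $\mathscr U(\mathbf s)=A$;
\item[{\rm(2)}] the valuations $v_{\mathbf s}$ are exactly the $v_<$ with $<$ adjacent to $\sigma$.
\end{enumerate}
\end{thm}

\begin{proof}
We first construct a seed datum. The units of $A$ are the scalar multiples of the monomials $x^g=y^g$ with $\theta(g)=0$. Since $A$ is factorial and $T^\times/A^\times$ has rank $|K|$, exactly $|K|$ prime divisors $E_k$, $k\in K$, of $U_w^-$ lie outside $\Spec T$. Define $e'_k\in N$ and $p'_k\in M$ by
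\[
\ord_{E_k}(y^g)=g\cdot e'_k,\qquad p'_k\cdot u=\omega(e'_k,u).
\]
The map $g\mapsto(g\cdot e'_k)_k$ is a surjection onto $\Z^K$ with kernel $\ker\theta$. Hence $(e'_k)$ is obtained from $(e_k)$ by a matrix in $GL_K(\Z)$, and $(p'_k)$ is obtained from $(p_k)$ by the same matrix. Thus $(p',e')$ is a seed datum, with skew-symmetric matrix $(\omega(e'_j,e'_k))_{j,k}$.

A monomial $y^g$ lies in $A$ if and only if $g\cdot e'_k\ge0$ for all $k$. In that case it equals $\vt_g^-$, by Lemma \ref{l:chart} (3) and a comparison of lowest terms. Hence
\[
\sigma^-=C_T=\{g\mid g\cdot e'_k>0\text{ for all }k\}.
\]
For $u\in N_\R$, the element $g=\omega(\cdot,u)$ satisfies $\theta(g)=\theta(u)$ and $g\cdot e'_k=p'_k\cdot u$. It follows that
\begin{equation}\label{e:sigma}
\sigma=\{u\in N_\R\mid p'_k\cdot u>0\text{ for all }k\in K\}.
\end{equation}
So an order is adjacent to $\sigma$ if and only if all $p'_k>0$. By Lemma \ref{l:same}, the seed of the datum $(p',e')$ in the coordinates $y$ satisfies (2). This remains true if we rescale the coordinates by constants.

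It remains to show that, after such a rescaling, $A=A(p',e')$ in the coordinates $y$. By Lemma \ref{l:chart} (1), the form $\omega$ is logarithmic on $T$. Its coefficients in $y$ are the same as in $x$, because $y^g/x^g$ has lowest term $1$ for an order with all $p_k<0$. Hence the residue of $\omega$ along $E_k$ is the restriction of $\dlog y^{p'_k}$.

On the other hand, $\omega$ is regular at the generic point of $E_k$. Thus $y^{p'_k}$ is a nonzero constant on $E_k$. As the $p'_k$ are independent, we may rescale the coordinates so that all these constants equal $-1$.

Fix $k$. Choose monomial coordinates $\xi,\zeta,w_3,\dots,w_m$ of $T$ such that $\zeta=y^{p'_k}$, $\ord_{E_k}\xi=1$, and $\ord_{E_k}w_i=0$. Write $1+\zeta=\xi^rh$, where $r\ge1$ and $\ord_{E_k}h=0$. By Lemma \ref{l:chart} (1), the form $\Omega$ is a nonzero constant multiple of
\[
\dlog\xi\wedge\dlog\zeta\wedge\bigwedge_{i\ge3}\dlog w_i
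=\zeta^{-1}\xi^{r-1}\,d\xi\wedge dh\wedge\bigwedge_{i\ge3}\dlog w_i.
\]
Since $\Omega$ does not vanish along $E_k$, we must have $r=1$, and the restrictions of $h,w_3,\dots,w_m$ to $E_k$ must be algebraically independent.

Write a nonzero $f\in T$ as a finite sum
\[
f=\sum_j\xi^j(1+\zeta)^{r_j}f_j(\zeta,w),
\]
where $r_j\ge0$ and $f_j$ is a Laurent polynomial with $f_j(-1,w)\ne0$. The $j$-th summand has order $j+r_j$ along $E_k$, with leading coefficient $h^{r_j}f_j(-1,w)$. Summands of equal order have distinct $r_j$, so their leading coefficients cannot cancel. Hence
\[
\ord_{E_k}(f)=\min_j(j+r_j).
\]
Thus $f$ is regular along $E_k$ if and only if, for every $j<0$, its component of $e'_k$-degree $j$ is divisible by $(1+y^{p'_k})^{-j}$. Since $A$ is normal, it consists of the elements of $T$ which are regular along all $E_k$. Therefore $A=A(p',e')$.
\end{proof}

Together with Lemma \ref{l:transfer} and Theorem \ref{t:main}, this proves Theorem C. The exchange matrix in the proof was read off from $\omega$. Hence, if $T$ is a cluster torus of the standard structure, then we recover its seed up to units and a change of frozen coordinates. In that case, the valuations in (2) are those of \cite{FO}.

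\begin{cor}\label{c:dense}
Suppose that the quiver of $\mathbf b$ is mutation equivalent to a disjoint union of quivers of Dynkin type, affine type, or tubular type $E_6^{(1,1)}$, $E_7^{(1,1)}$, $E_8^{(1,1)}$. Then every open algebraic torus in $U_w^-$ is a cluster torus of the standard structure. For regular $\lambda$, the special fibers of the Poisson toric degenerations of $(X(w),\mathcal L_\lambda)$ are exactly those of \cite[Theorem C]{FO}.
\end{cor}

\begin{proof}
The same hypothesis holds for $-\mathbf b$. For these types, the union of the cluster $g$-vector cones is dense in $\R^K$ \cite{PY}. The cone $C_T$ of a standard cluster torus contains the preimage of the interior of its $g$-vector cone. Hence every $\sigma^-$ meets such a cone $C_T$. By Lemma \ref{l:transfer} and the disjointness of chambers, we have $T(\sigma^-)=T$. The last assertion follows from Theorems \ref{t:families} and \ref{t:seed}.
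\end{proof}

For the longest element $w_0$, the cluster type is finite in types $A_1,\dots,A_4$. It is $E_8^{(1,1)}$ in type $A_5$, and $E_6^{(1,1)}$ in type $D_4$ (see \cite{GLS}). This gives Corollary D (1).

\begin{cor}\label{c:finite}
All orders on $M$ satisfy the conditions of Theorem \ref{t:main} if and only if the standard cluster structure on $A$ is of finite type.
\end{cor}

\begin{proof}
In finite type, Corollary \ref{c:dense} and its proof show that there are finitely many chambers, with dense union. Suppose that an order is adjacent to none of them. For each chamber, choose a cone \eqref{e:cone} which misses it. The intersection of these cones is nonempty and open, and misses all chambers. This is a contradiction.

Conversely, suppose that every order is adjacent to a chamber. Recording the signs of the nonzero elements of $M$, we regard the set of orders as a closed, hence compact, subset of $\{+,-\}^{M\setminus\{0\}}$. By \eqref{e:sigma}, the orders adjacent to a given chamber form a nonempty open subset. These subsets are disjoint and cover the space, so there are finitely many chambers. By Lemma \ref{l:transfer}, there are finitely many torus charts, and hence finitely many cluster $g$-vector cones. The cluster structure is therefore of finite type.
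\end{proof}

\end{document}
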